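\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mz}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Noncommutative $L^1$ cohomology and stability]{Noncommutative $L^1$ cohomology and trace norm stability of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be the predual of a von Neumann algebra, and let $\Gamma$ be a lattice in a simple group of rank $r\geq 2$ over a local field of characteristic zero. We show that for every isometric representation of $\Gamma$ on $B$, the map $H^k(\Gamma;B^\Gamma)\to H^k(\Gamma;B)$ is an isomorphism in all degrees $k<r$. Thus the higher Kazhdan property of Bader and Sauer holds with noncommutative $L^1$ coefficients. In particular, every affine isometric action of $\Gamma$ on the trace class, or on the dual of a $C^*$-algebra, has a fixed point. We deduce that lattices in non-Hermitian groups of rank at least three, for example $SL_n(\Z)$ with $n\geq 4$, are stable in the trace norm at a linear rate. This settles the endpoint $p=1$ of the Schatten norm stability problem for these groups.
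\end{abstract}

\section{\textbf{Introduction and main results}}\label{sec:Intro}

Many rigidity phenomena for a group $\Gamma$ come from the vanishing of cohomology with Banach coefficients. Kazhdan's property (T) is the vanishing of $H^1$ for unitary representations. The vanishing of $H^2$ is related to \textit{stability}. Let $\Gamma=\langle S\mid R\rangle$ be finitely presented, and let $\|\cdot\|_p$ be the unnormalized Schatten $p$-norm. The \textit{defect} of a map $\varphi\colon S\to U(N)$ is
$$
\df_p(\varphi)=\max_{w\in R}\|\varphi(w)-1\|_p .
$$
The group $\Gamma$ is called \textit{$p$-stable} if maps of small defect are $\|\cdot\|_p$-close to representations, uniformly in $N$. De Chiffre--Glebsky--Lubotzky--Thom \cite{DGLT} showed that stability follows from the vanishing of $H^2$ with coefficients in ultraproducts of the normed matrix spaces. These ultraproducts are noncommutative $L^p$ spaces.

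In what follows, $G$ is the group of $F$-points of a connected, simply connected, almost $F$-simple group of rank $r\geq2$, where $F$ is a local field of characteristic zero. The next theorem collects the earlier results closest to ours.

\begin{thm}\label{thm:known}
Let $\Gamma$ be a lattice in $G$.
\begin{enumerate}[{\rm (i)}]
\item {\rm (\cite{BS1})} If $\cH$ is a unitary representation of $\Gamma$ without non-zero invariant vectors, then $H^k(\Gamma;\cH)=0$ for $k<r$.
\item {\rm (\cite{BFGM}, \cite{BGM})} Every affine isometric action of $\Gamma$ on a commutative $L^1$ space has a fixed point.
\item {\rm (\cite{DGLT}, \cite{LO})} Let $1<p<\infty$. Suitable cocompact lattices in non-Archimedean groups of higher rank with large residue field are $p$-stable.
\end{enumerate}
\end{thm}

For $p=2$, statement (iii) was extended to large classes of real lattices in \cite{BLSW}. The fixed point property is now known for all superreflexive spaces \cite{Op}, \cite{LS}, and in the non-Archimedean case for all spaces of non-trivial type \cite{Laf}, \cite{Liao}. Bader and Sauer \cite{BS2} deduced from (ii) that $H^2$ with commutative $L^1$ coefficients is Hausdorff. Vanishing below the rank for commutative $L^p$ coefficients has been announced in their joint work with Saar Bader and Shaked Bader (see \cite{BS3}), and we claim no novelty in the commutative case.

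The method of Lubotzky and Oppenheim \cite{LO} leaves out $p=1$. Indeed, noncommutative $L^1$ spaces are in general not reflexive, have trivial type, and do not embed in commutative $L^1$ spaces. The companion question on \textit{approximability} at $p=1$ was answered by Bachner--Glebsky--Lubotzky--Weinberger \cite{BGLW}. To our knowledge, the cohomology vanishing and the $1$-stability of higher rank lattices have remained open. We prove both.

By a \textit{noncommutative $L^1$ space} we mean the predual of an arbitrary von Neumann algebra.

\begin{thm}\label{thm:main}{\rm (Main Theorem)}
Let $\Gamma$ be $G$ or a lattice in $G$. For every isometric representation of $\Gamma$ on a noncommutative $L^1$ space $B$, the natural map
$$
H^k(\Gamma;B^\Gamma)\longrightarrow H^k(\Gamma;B)
$$
is an isomorphism for $0\leq k<r$. Moreover, in these degrees every class comes from $H^k(G;B^\Gamma)$, where $G$ acts trivially on $B^\Gamma$.
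\end{thm}

The lattice need not be cocompact, and there is no condition on the residue field. The range $k<r$ cannot be enlarged in general (Remark~\ref{rem:sharp}). For noncommutative algebras, the theorem appears to be new already for $k=1$.

The proof is an induction on the rank with two steps. The first step gains one degree of vanishing from a commuting isometry. It uses a projection from the bidual in place of reflexivity. We write $X^\omega$ for an ultrapower of $X$.

\begin{thm}\label{thm:comm}
Let $\Lambda$ be a group of type $FP_\infty$, and let $\Lambda\times\Z^d$ act on a Banach space $X$ by linear isometries. Suppose that
\begin{enumerate}[{\rm (1)}]
\item there is a bounded equivariant projection $X^{**}\to X$;
\item some $a\in\Z^d$ fixes no non-zero vector of $X$;
\item $H^k(\Lambda;X^\omega)=0$ for all $k<m$.
\end{enumerate}
Then $H^k(\Lambda\times\Z^d;X)=0$ for all $k\leq m$.
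\end{thm}

In degree one and for superreflexive spaces, the use of a commuting subgroup with spectral gap to bound a cocycle appears in \cite[\S5]{BFGM} and in Mimura \cite[Theorem 1.3]{Mim}. The use of ultrapowers to obtain closed range in higher degrees is due to Bader and Sauer \cite{BS1}, \cite{BS2}.

The second step passes from Levi subgroups to the ambient group.

\begin{thm}\label{thm:Levi}
Let $M$ be a semisimple group over $F$ of rank $m\geq1$, with simple roots $\Delta$ and standard Levi subgroups $L_I$ $(I\subset\Delta)$. Let $X$ be an $M$-module. If $H^k(L_I;X)=0$ whenever $I\neq\Delta$ and $k\leq|I|$, then $H^k(M;X)=0$ for $k<m$.
\end{thm}

This is the opposition complex method of \cite{BS1}, which builds on \cite{vH} and \cite{Mon}. We include a proof for arbitrary Banach coefficients.

To alternate these two steps we need a class of modules which is closed under restriction, ultrapowers and induction, and in which conditions (1) and (2) persist. The quotient $B/B^G$ need not be a noncommutative $L^1$ space, so the class has to be larger. We construct it in Section~\ref{sec:adm}, using the Mazur map and the fixed point theorem of Bader--Gelander--Monod.

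Our first application is to stability. We call $G$ \textit{non-Hermitian} if $H^2(G;\R)=0$. This excludes only the real groups whose symmetric space is Hermitian \cite{BW}.

\begin{cor}\label{cor:stab}
Suppose that $r\geq3$ and that $G$ is non-Hermitian. Let $\Gamma=\langle S\mid R\rangle$ be a lattice in $G$. Then there exist $\varepsilon,C>0$ with the following property. For every Hilbert space $\cH$ and every map $\varphi\colon S\to U(\cH)$ with $\df_1(\varphi)\leq\varepsilon$, there is a unitary representation $\pi$ of $\Gamma$ on $\cH$ such that
$$
\max_{s\in S}\|\varphi(s)-\pi(s)\|_1\leq C\df_1(\varphi).
$$
In particular, $SL_n(\Z)$ is $1$-stable for $n\geq4$.
\end{cor}

The other applications hold for all $r\geq2$. In (ii), cochains are taken with respect to a fixed free resolution of finite type.

\begin{cor}\label{cor:other}
Let $\Gamma$ be a lattice in $G$.
\begin{enumerate}[{\rm (i)}]
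\item Every affine isometric action of $\Gamma$ on a noncommutative $L^1$ space has a fixed point.
\item There is $C>0$ such that, for every isometric representation of $\Gamma$ on a noncommutative $L^1$ space, every cochain $c$ of degree $k<r$ lies within distance $C\|dc\|$ of the space of cocycles.
\item If $\Gamma$ acts on a $C^*$-algebra $A$ without invariant states, then $H_k(\Gamma;A)=0$ for $k<r$.
\end{enumerate}
\end{cor}

\textit{Organization of this paper}: Section~\ref{sec:Pre} fixes the tools. Theorems~\ref{thm:comm} and~\ref{thm:Levi} are proved in Sections~\ref{sec:comm} and~\ref{sec:Levi}. Section~\ref{sec:adm} carries out the induction and treats the group $G$. Section~\ref{sec:lat} treats lattices, and Section~\ref{sec:appli} contains the proofs of the corollaries.

\bigskip

\noindent
\textit{\textbf{Notation and convention.}}

Banach spaces are complex, and linear and affine maps are understood over $\C$. An \textit{isometry} of a Banach space is linear and surjective. Topological groups are locally compact and second countable. A \textit{module} is a Banach space with a strongly continuous isometric representation, and $H^k$ is continuous cohomology. A \textit{semisimple group} is the group of $F$-points of a connected semisimple $F$-group, and its rank is the $F$-rank. We fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Measurable vector-valued functions are essentially separably valued, and $L^0$ denotes their classes modulo null sets. Homogeneous spaces carry their invariant measure class.

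\section{\textbf{Preliminaries}}\label{sec:Pre}

\subsection{\textbf{Noncommutative $L^1$ spaces}}

A Banach space $B$ is \textit{$L$-embedded} if there is a projection $P\colon B^{**}\to B$ with $\|\xi\|=\|P\xi\|+\|\xi-P\xi\|$ for all $\xi\in B^{**}$. Such a projection is unique \cite[I.1.2]{HWW}. Hence it commutes with every isometry of $B$. We use the following facts.
\begin{itemize}
\item Noncommutative $L^1$ spaces are $L$-embedded \cite[III.2.14]{Tak}.
\item Their class is closed under ultraproducts (\cite{Gro}, \cite{Ray}; see also \cite{AH}) and under $B\mapsto L^1(\Omega;B)$ for probability spaces $\Omega$ \cite[IV.7]{Tak}.
\item A group of affine isometries of an $L$-embedded space which has a bounded orbit has a fixed point \cite[Theorem A]{BGM}.
\end{itemize}

\begin{defn}\label{def:pair}
An \textit{$L^1$ pair} with constants $(n,C)$ is a noncommutative $L^1$ space $B$ together with a closed subspace $U$, such that there are isometries $\sigma_1,\ldots,\sigma_n$ of $B$ which fix $U$ pointwise and satisfy
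$$
\dist(\xi,U)\leq C\sum_{i=1}^n\|\sigma_i\xi-\xi\|\qquad(\xi\in B).
$$
\end{defn}

In particular, $U$ is the common fixed space of the $\sigma_i$.

\begin{lem}\label{lem:pair}
Let $(B,U)$ be an $L^1$ pair.
\begin{enumerate}[{\rm (i)}]
\item The space $U$ is $L$-embedded. There is a contractive projection $(B/U)^{**}\to B/U$ which commutes with all isometries of $B$ preserving $U$.
\item The pair $(L^1(\Omega;B),L^1(\Omega;U))$ is an $L^1$ pair with the same constants, and its quotient is $L^1(\Omega;B/U)$.
\item An ultraproduct of $L^1$ pairs with common constants is an $L^1$ pair, and its quotient is the ultraproduct of the quotients.
\end{enumerate}
\end{lem}

\begin{proof}
The subspace $U^{**}=U^{\perp\perp}$ of $B^{**}$ is fixed pointwise by every $\sigma_i^{**}$. Since $P$ commutes with the $\sigma_i$, we have $P(U^{\perp\perp})=U$. So $P$ restricts to $U^{**}$ and descends to $(B/U)^{**}=B^{**}/U^{\perp\perp}$. This proves (i).

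For (ii), let the $\sigma_i$ act pointwise. Approximation by simple functions gives $\dist(f,L^1(\Omega;U))=\int\dist(f(x),U)\,dx$, and we integrate the defining inequality. For (iii), take the ultraproducts of the $\sigma_i$ and pass to the limit in that inequality.
\end{proof}

Let $\cN$ be a von Neumann algebra, and identify its predual with the Haagerup space $L^1(\cN)$. For $\xi\in L^1(\cN)$ with polar decomposition $\xi=w|\xi|$, put
$$
\mz(\xi)=w|\xi|^{1/2}\in L^2(\cN),\qquad \phi_\xi(\eta)=\mathrm{tr}(w^*\eta)\quad(\eta\in L^1(\cN)).
$$
The \textit{Mazur map} $\mz$ is a bijection, and $\|\mz(\xi)\|^2=\|\xi\|=\phi_\xi(\xi)$. Ricard \cite{Ric} proved that on unit balls $\mz$ is $\frac12$-H\"older and $\mz^{-1}$ is Lipschitz. By homogeneity, there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:Mazur}
\begin{aligned}
\|\mz(\xi)-\mz(\eta)\|^2&\leq C_0\|\xi-\eta\|,\\
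\|\mz^{-1}(u)-\mz^{-1}(v)\|&\leq C_0\|u-v\|\,(\|u\|+\|v\|).
\end{aligned}
\end{equation}
The first assertion of the next lemma is the case $p=1$ of an observation of Olivier \cite{Ol}.

\begin{lem}\label{lem:Mazur}
Let $T$ be an isometry of $L^1(\cN)$. Then $\mz T\mz^{-1}$ is a unitary operator on $L^2(\cN)$, and $\phi_{T\xi}\circ T=\phi_\xi$ for all $\xi$.
\end{lem}

\begin{proof}
By Kadison's theorem \cite{Kad}, $T^*x=vJ(x)$, where $v$ is unitary and $J$ is a Jordan $*$-automorphism. Moreover, $J$ is the direct sum of a $*$-isomorphism and a $*$-anti-isomorphism. Thus $T$ is right multiplication by $v$ followed by the predual map of $J$.

For the multiplication, both assertions follow from the polar decomposition $\xi v=(wv)(v^*|\xi|v)$. The spaces $L^p(\cN)$, the trace and the polar decomposition are natural under $*$-isomorphisms and direct sums. Finally, $\mz$ and $\phi_\xi$ do not change when $\cN$ is replaced by its opposite algebra, because $w|\xi|^{1/2}=|\xi^*|^{1/2}w$ and $\mathrm{tr}(w^*\eta)=\mathrm{tr}(\eta w^*)$.
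\end{proof}

Consequently, an isometric representation on $L^1(\cN)$ is conjugate by $\mz$ to a unitary representation on $L^2(\cN)$. Also, if $\xi\neq0$ is an invariant vector, then $\phi_\xi$ is an invariant functional which does not vanish at $\xi$.

\subsection{\textbf{Cohomology}}\label{subsec:coh}

Let $H$ be a closed subgroup of a topological group $Q$, and let $X$ be an $H$-module. The homogeneous complex
\begin{equation}\label{eq:L0}
L^0(Q^{\bullet+1};X)^H
\end{equation}
computes $H^\bullet(H;X)$. If $p\colon Q\to H$ is a left $H$-equivariant Borel map, the isomorphism is induced by $c\mapsto c\circ(p,\ldots,p)$. For separable $X$, this is Moore's Shapiro lemma \cite{Moo} combined with the equality of measurable and continuous cohomology \cite[Theorem A]{AM}. The general case follows by taking the directed union over separable submodules.

If $\Lambda$ is a cocompact lattice in $Q$ and $X$ is a $Q$-module, then the restriction $H^k(Q;X)\to H^k(\Lambda;X)$ is injective. A left inverse is given by averaging continuous cochains over $\Lambda\backslash Q$.

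For a discrete group $\Lambda$ of type $FP_\infty$, we fix a free resolution of finite type. Its cochain spaces are $C^k(X)=X^{n_k}$, with the sum norm. The differentials are matrices over the group ring which do not depend on $X$. We write $Z^k(X)$ and $dC^{k-1}(X)$ for the cocycles and coboundaries, with $C^{-1}(X)=0$. Cocompact lattices in semisimple groups, and all lattices in $G$, are finitely presented and of type $FP_\infty$.

\subsection{\textbf{Levi subgroups}}\label{subsec:Levi}

Let $M$ be a semisimple group of rank $m$. Fix a maximal split torus and a set $\Delta$ of simple roots. For $I\subset\Delta$, let $P_I$ and $P_I^-$ be the standard parabolic subgroup and its opposite, indexed so that $P_\Delta=M$. Let $N_I$ be the unipotent radical of $P_I$, and put $L_I=P_I\cap P_I^-$. We write $M_I$ and $S_I$ for the $F$-points of the derived group and of the maximal split central torus of this Levi subgroup.

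The group $M_I$ is semisimple of rank $|I|$, and $S_I\cong(F^\times)^d$ with $d=m-|I|$. The product map $M_I\times S_I\to L_I$ has finite kernel and closed cocompact image. See \cite{BT} for this structure theory.

\begin{lem}\label{lem:Levi}
Let $I\neq\Delta$. Then $L_I$ has a cocompact lattice $\Lambda_I\times\Z^d$, where $\Lambda_I$ is a cocompact lattice in $M_I$ and $\Z^d\subset S_I$. For every non-trivial $a\in\Z^d$, there is a discrete non-amenable subgroup $H<M$ such that $X^a\subset X^H$ for every $M$-module $X$.
\end{lem}

\begin{proof}
The lattice $\Lambda_I$ exists by \cite{Bor} and \cite{BH}, since $F$ has characteristic zero. Choose $t\in F$ with $|t|>1$, and take $\Z^d=(t^{\Z})^d\subset S_I$. This group is torsion-free, so it meets $M_I$ trivially. The first assertion follows.

There is a root $\alpha$ with $|\alpha(a)|\neq1$. The Jacobson--Morozov theorem gives an algebraic homomorphism $SL_2(F)\to M$ with finite kernel which maps the two elementary subgroups into the root groups of $\alpha$ and $-\alpha$. If $u$ is in one of these root groups, then $a^jua^{-j}\to1$ as $j\to+\infty$ or as $j\to-\infty$. For $\xi\in X^a$ we have $\|u\xi-\xi\|=\|a^jua^{-j}\xi-\xi\|$, so $u\xi=\xi$. Thus $\xi$ is fixed by the image of $SL_2(F)$. Take for $H$ the image of a discrete free subgroup of rank two.
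\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:comm}}}\label{sec:comm}

\begin{lem}\label{lem:closed}
Under condition $(3)$ of Theorem~\ref{thm:comm}, we have $H^k(\Lambda;X)=0$ for $k<m$, and $dC^{m-1}(X)$ is closed in $C^m(X)$.
\end{lem}

\begin{proof}
Let $0\leq k<m$. We claim that for some $C$,
$$
\dist(c,dC^{k-1}(X))\leq C\|dc\|\qquad(c\in C^k(X)).
$$
Otherwise there are $c_n$ with $\|c_n\|\leq2$, $\dist(c_n,dC^{k-1}(X))=1$ and $dc_n\to0$. The sequence $(c_n)$ defines a cocycle with values in $X^\omega$. By (3), there is a bounded sequence $(b_n)$ with $\lim_\omega\|c_n-db_n\|=0$. This is a contradiction.

The claim shows that $dC^k(X)$ is closed and that $dC^{k-1}(X)$ is dense in $Z^k(X)$. Since this holds for every $k<m$, the lemma follows.
\end{proof}

\begin{proof}(\textit{Theorem \ref{thm:comm}})
By Lemma~\ref{lem:closed} and the Hochschild--Serre spectral sequence, $H^k(\Lambda\times\Z^d;X)=0$ for $k<m$, and
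$$
H^m(\Lambda\times\Z^d;X)\cong H^m(\Lambda;X)^{\Z^d}.
$$
Here $\Z^d$ acts through the coefficients. Let $c\in Z^m(X)$ have an $a$-invariant class, and put $c_n=\frac1n\sum_{j=0}^{n-1}a^jc$. Then
$$
c_n-c\in dC^{m-1}(X),\qquad\|c_n-c\|\leq2\|c\|,\qquad\|ac_n-c_n\|\leq\tfrac2n\|c\|.
$$
Since $dC^{m-1}(X)$ is closed, the open mapping theorem gives a \textit{bounded} sequence $(b_n)$ with $c_n-c=db_n$.

Take the weak-$*$ limits of $(c_n)$ and $(b_n)$ along $\omega$ in the bidual, and apply the projection in (1) to each coordinate. We obtain $\bar c\in C^m(X)$ and $\bar b\in C^{m-1}(X)$. Both operations commute with $a$ and with $d$. Therefore $\bar c-c=d\bar b$ and $a\bar c=\bar c$. By (2) we have $\bar c=0$, so $c$ is a coboundary.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:Levi}}}\label{sec:Levi}

Fix an order on $\Delta$ and a Banach space $X$. A \textit{cube} in a topological group $Q$ is a family $(Q_T)_{T\subset\Delta}$ of closed subgroups which decreases as $T$ increases. For a standard $\sigma$-finite measure space $Y$, a cube defines a complex
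\begin{equation}\label{eq:cube}
K^q=\bigoplus_{|T|=q}L^0(Q/Q_T\times Y;X)\qquad(0\leq q\leq m).
\end{equation}
Its differential $\delta$ is the alternating sum of the pull-back maps. We call the cube \textit{acyclic in $Q$} if, for every $Y$, this complex has no cohomology in degrees $q<m$.

Suppose that $Q$ is a closed subgroup of $Q'$. A Borel section gives compatible identifications $Q'/Q_T\cong Q/Q_T\times Q'/Q$. Absorbing $Q'/Q$ into $Y$, we see that a cube which is acyclic in $Q$ is acyclic in $Q'$.

\begin{lem}\label{lem:random}
Let $\mathcal Z$ be a simplicial complex whose vertices have types in $\Delta$, and let $Q$ act on $\mathcal Z$ preserving types. Suppose that the simplices of type $T$ form the $Q$-set $Q/Q_T$, where $Q_\emptyset=Q$, and that the face maps are the natural projections. If $\widetilde H_j(\mathcal Z;\Z)=0$ for $j<m-1$, then $(Q_T)$ is acyclic in $Q$.
\end{lem}

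\begin{proof}
Put $\mathcal Z_q=\bigsqcup_{|T|=q}Q/Q_T$. The augmented chain complex $\Z[\mathcal Z_\bullet]$ is exact for $q<m$. So we can choose maps $h_q\colon\mathcal Z_q\to\Z[\mathcal Z_{q+1}]$ for $0\leq q<m$ such that
$$
\partial h_q+h_{q-1}\partial=\mathrm{id},\qquad h_{-1}=0.
$$
Finite chains form a standard Borel space, and $\partial$ is a Borel map. By the Jankov--von Neumann theorem \cite[18.1]{Kec}, $\partial$ has a universally measurable section over its image. Hence the $h_q$ can be chosen universally measurable.

Let $f\in K^q$ be a cocycle with $q<m$. Choose a Borel representative, and extend it additively to chains. For $g\in Q$ and $\tau\in\mathcal Z_{q-1}$, put $b_g(\tau,y)=f(g\,h_{q-1}(g^{-1}\tau),y)$. If $q=0$, put $b_g=0$. For all $\sigma\in\mathcal Z_q$ we have
$$
f(\sigma,y)-\delta b_g(\sigma,y)=\delta f\big(g\,h_q(g^{-1}\sigma),y\big).
$$
For each \textit{fixed} $\tau\in\mathcal Z_{q+1}$, transitivity gives $\delta f(g\tau,y)=0$ for almost every $(g,y)$. Substitute $\sigma=g\sigma'$ and apply Fubini's theorem. It follows that the right-hand side vanishes for almost every $(g,\sigma,y)$. Thus $f=\delta b_g$ in $K^q$ for almost every $g$.
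\end{proof}

We apply this lemma to the subcomplex of a spherical building spanned by the vertices of $m$ prescribed types. Such a subcomplex has no reduced homology below its dimension $m-1$. This is the type-selected Solomon--Tits theorem \cite{Bj}.

\begin{prop}\label{prop:opp}
The cube $(L_{\Delta\setminus T})_{T\subset\Delta}$ is acyclic in $M$.
\end{prop}

\begin{proof}
For a function $e\colon\Delta\to\{0,1,2\}$, put
$$
Q(e)=P_J\cap L_I,\qquad\text{where }J=e^{-1}(0),\ \ I=e^{-1}(\{0,1\}).
$$
This group decreases as $e$ increases. Suppose that a pair $i_\alpha<j_\alpha$ in $\{0,1,2\}$ is given for each $\alpha\in\Delta$. We then get a cube $T\mapsto Q(e_T)$, where $e_T(\alpha)=j_\alpha$ for $\alpha\in T$ and $e_T(\alpha)=i_\alpha$ otherwise. The cube in the statement is the one in which every pair is $(0,2)$. We show that all these cubes are acyclic, by induction on the number of pairs equal to $(0,2)$.

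First suppose that there is no such pair. Let $E$ be the set of roots with pair $(0,1)$, so that the other roots have pair $(1,2)$. For $T\subset\Delta$ we have $Q(e_T)=P_J\cap L_I$, with
$$
J=E\setminus T\ \subset\ E\ \subset\ I=\Delta\setminus(T\setminus E).
$$
All these groups lie in $P_E$. Consider the map
$$
P_E/(P_J\cap L_I)\longrightarrow P_E/P_J\times M/P_I^-,\qquad g\longmapsto(gP_J,gP_I^-).
$$
It is injective, because $P_J\subset P_I$ and $P_I\cap P_I^-=L_I$. The group $N_I\subset N_E$ acts trivially on $P_E/P_J$, and its orbit through the base point of $M/P_I^-$ is the big cell. So the image is the product of $P_E/P_J$ with the big cell, which is open and conull. These maps preserve measure classes and are compatible with the projections as $T$ varies.

Now $P_E/P_J=L_E/(P_J\cap L_E)$. Hence the targets are the sets of simplices of the join of two complexes. One is the building of $L_E$. The other is the subcomplex of the building of $M$ with types in $\Delta\setminus E$, labelled by means of the opposite parabolic subgroups. This join is a type-selected subcomplex of the building of $L_E\times M$, and it has $m$ types. Lemma~\ref{lem:random}, applied to $L_E\times M$, shows that the complex \eqref{eq:cube} of our cube in $P_E$ is exact below degree $m$. So the cube is acyclic in $P_E$, and hence in $M$.

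Next suppose that the pair of some root $\alpha$ is $(0,2)$. Keep the other pairs, and set the value at $\alpha$ to $0$, $1$ and $2$ in turn. We obtain three complexes and two pull-back maps
$$
K_0\xrightarrow{\ u\ }K_1\xrightarrow{\ v\ }K_2 .
$$
Write $\Fib$ for the mapping cone, shifted so that $\Fib(u)^q=K_0^q\oplus K_1^{q-1}$. Up to signs, the complex of our cube is $\Fib(vu)$. The complexes $\Fib(u)$ and $\Fib(v)$ belong to the cubes in which the pair of $\alpha$ is replaced by $(0,1)$ and $(1,2)$. These cubes are acyclic by induction. The exact sequence
$$
H^q(\Fib(u))\longrightarrow H^q(\Fib(vu))\longrightarrow H^q(\Fib(v))
$$
completes the proof.
\end{proof}

\begin{proof}(\textit{Theorem \ref{thm:Levi}})
Consider the double complex
$$
D^{q,n}=\bigoplus_{|T|=q}L^0(M^{n+1};X)^{L_{\Delta\setminus T}}\qquad(0\leq q\leq m,\ n\geq0).
$$
For a closed subgroup $H<M$, the formula
$$
\tilde f(gH,g_1,\ldots,g_n)=g\,f(g^{-1},g^{-1}g_1,\ldots,g^{-1}g_n)
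$$
identifies $L^0(M^{n+1};X)^H$ with $L^0(M/H\times M^n;X)$. By Proposition~\ref{prop:opp}, each row $D^{\bullet,n}$ is exact for $q<m$. So the total complex $D$ has no cohomology below degree $m$.

For $q\geq1$, the column $D^{q,\bullet}$ has no cohomology in degrees $n\leq m-q$, by \eqref{eq:L0} and the hypothesis. So the subcomplex $D'$ formed by these columns has no cohomology in total degrees $\leq m$. The quotient $D/D'$ computes $H^\bullet(M;X)$. For $k<m$, both outer terms of the exact sequence
$$
H^k(D)\longrightarrow H^k(M;X)\longrightarrow H^{k+1}(D')
$$
are therefore zero.
\end{proof}

\section{\textbf{Admissible modules and induction on the rank}}\label{sec:adm}

\begin{defn}\label{def:adm}
A module $X$ of a semisimple group $M$ is \textit{admissible} if the following two conditions hold.
\begin{enumerate}[(a)]
\item We have $X=B/U$, where $(B,U)$ is an $L^1$ pair, $B$ is an $M$-module and $U$ is a submodule.
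\item For every discrete non-amenable subgroup $H<M$, there are a finite set $S\subset H$ and $\kappa>0$ such that
$$
\sum_{s\in S}\|sf-f\|\geq\kappa\|f\|
$$
for every measure preserving action of $H$ on a probability space $\Omega$ and every $f\in L^1(\Omega;X)$. Here $H$ acts diagonally.
\end{enumerate}
\end{defn}

The isometries $\sigma_i$ of Definition~\ref{def:pair} need not come from $M$, and $M$ may act non-trivially on $U$. Admissibility passes to closed semisimple subgroups.

\begin{prop}\label{prop:base}
If a noncommutative $L^1$ space $B$ is a $G$-module, then $B/B^G$ is admissible.
\end{prop}

\begin{proof}
Put $U=B^G$. Let $\cH$ be the unitary representation given by Lemma~\ref{lem:Mazur}. Then $\cH^G=\mz(U)$. Let $\cH_0$ be the orthogonal complement of $\cH^G$.

Since $r\geq2$, the space $\cH_0$ has a dense set of vectors with matrix coefficients in $L^q(G)$ for some $q<\infty$ \cite{Cow}, \cite{Oh}. Hence some tensor power $\cH_0^{\otimes n}$ embeds in a multiple of the regular representation of $G$ \cite{CHH}.

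Fix a discrete non-amenable subgroup $H<G$. By Kesten's theorem, there are a finite set $S\subset H$ and $\kappa_0>0$ such that $\sum_{s\in S}\|s\zeta-\zeta\|\geq\kappa_0\|\zeta\|$ in every multiple of $\ell^2(H)$. For any unitary representation $\mathcal K$ of $H$, Fell absorption embeds $(\mathcal K\otimes\cH_0)^{\otimes n}$ in such a multiple. Taking $\zeta=\eta^{\otimes n}$, we get
\begin{equation}\label{eq:Hgap}
\sum_{s\in S}\|s\eta-\eta\|\geq\frac{\kappa_0}{n}\|\eta\|\qquad(\eta\in\mathcal K\otimes\cH_0).
\end{equation}

Let $H$ act on $\Omega$, and let $f\in L^1(\Omega;B)$. Apply $\mz$ pointwise, and let $v$ be the orthogonal projection of $\mz(f)$ to $L^2(\Omega;\cH^G)$. By \eqref{eq:Hgap} with $\mathcal K=L^2(\Omega)$ and the first line of \eqref{eq:Mazur},
$$
\|\mz(f)-v\|_2^2\leq C_1\sum_{s\in S}\|sf-f\|_1 .
$$
By the second line of \eqref{eq:Mazur} and the Cauchy--Schwarz inequality,
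$$
\|f-\mz^{-1}(v)\|_1\leq2C_0\|\mz(f)-v\|_2\,\|f\|_1^{1/2}.
$$
The function $\mz^{-1}(v)$ takes values in $U$. Hence
\begin{equation}\label{eq:sqrt}
\dist\big(f,L^1(\Omega;U)\big)^2\leq C_2\,\|f\|_1\sum_{s\in S}\|sf-f\|_1 ,
\end{equation}
where $C_2$ does not depend on $\Omega$ or $f$.

Take $\Omega$ to be a point. Apply \eqref{eq:sqrt} to $\xi-u$, and take the infimum over $u\in U$. This gives $\dist(\xi,U)\leq C_2\sum_{s\in S}\|s\xi-\xi\|$. So $(B,U)$ is an $L^1$ pair, and (a) holds.

Suppose that (b) fails for $H$ and this set $S$. Then there are actions of $H$ on spaces $\Omega_j$ and functions $f_j\in L^1(\Omega_j;B)$ such that, with $U_j=L^1(\Omega_j;U)$,
$$
\|f_j\|\leq2,\qquad\dist(f_j,U_j)=1,\qquad\dist(sf_j-f_j,U_j)\to0\quad(s\in S).
$$
Let $(\widehat B,\widehat U)$ be the ultraproduct of the pairs $(L^1(\Omega_j;B),U_j)$, and put $f=(f_j)\in\widehat B$. The group $\langle S\rangle$ preserves the affine subspace $f+\widehat U$ and has bounded orbits there. By Lemma~\ref{lem:pair}, the space $\widehat U$ is $L$-embedded. So \cite[Theorem A]{BGM} gives a fixed point in $f+\widehat U$.

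Represent this point by a bounded sequence $f_j'\in f_j+U_j$. Then $\dist(f_j',U_j)=1$, while $\lim_\omega\sum_{s\in S}\|sf_j'-f_j'\|=0$. This contradicts \eqref{eq:sqrt}.
\end{proof}

Let $\Lambda$ be a lattice in a topological group $Q$, and let $Y$ be a $\Lambda$-module. We write $\Ind_\Lambda^QY$ for the space of measurable maps $f\colon Q\to Y$ such that
$$
f(x\lambda)=\lambda^{-1}f(x)\quad(\lambda\in\Lambda),\qquad\|f\|=\int_{Q/\Lambda}\|f(x)\|\,dx<\infty .
$$
It is a $Q$-module under left translation.

\begin{lem}\label{lem:indadm}
Let $X$ be an admissible $M$-module and $\Lambda$ a cocompact lattice in $M$. Then $\Ind_\Lambda^M(X^\omega)$ is an admissible $M$-module.
\end{lem}

\begin{proof}
Write $X=B/U$, and let $\mathcal D$ be a relatively compact Borel fundamental domain for $M/\Lambda$. As a pair of Banach spaces,
$$
\big(\Ind_\Lambda^M(B^\omega),\Ind_\Lambda^M(U^\omega)\big)=\big(L^1(\mathcal D;B^\omega),L^1(\mathcal D;U^\omega)\big).
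$$
So (a) follows from Lemma~\ref{lem:pair}.

Fix $H$, $S$ and $\kappa$ as in (b) for $X$, and let $H$ act on $\Omega$. The map $f\mapsto\big((z,x\Lambda)\mapsto xf(z,x)\big)$ is an $H$-equivariant isometry
$$
L^1(\Omega;\Ind_\Lambda^MX)\longrightarrow L^1(\Omega\times M/\Lambda;X).
$$
Thus the inequality in (b) holds for $\Ind_\Lambda^MX$, with the same $S$ and $\kappa$.

Now let $f\in L^1(\Omega\times\mathcal D;X^\omega)$ be a simple function. Choose representing sequences for its finitely many values. This gives simple functions $f_j\in L^1(\Omega\times\mathcal D;X)$ on a common partition. For each $s\in S$, the set $s^{-1}\mathcal D$ meets only finitely many of the sets $\mathcal D\lambda$. Hence the functions $sf_j-f_j$ are also simple on a common finite partition, and they represent $sf-f$. It follows that
$$
\sum_{s\in S}\|sf-f\|=\lim_\omega\sum_{s\in S}\|sf_j-f_j\|\geq\kappa\lim_\omega\|f_j\|=\kappa\|f\|.
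$$
Simple functions are dense, so (b) holds.
\end{proof}

We next compare the cohomology of a lattice with that of the induced module. By Fubini's theorem, every $\Phi\in L^0(Q^{k+1};\Ind_\Lambda^QY)^Q$ has the form
$$
\Phi(g_0,\ldots,g_k)(x)=f(x^{-1}g_0,\ldots,x^{-1}g_k)
$$
for a unique $f\in L^0(Q^{k+1};Y)^\Lambda$. The assignment $\Phi\mapsto f$ is a chain map. By \eqref{eq:L0}, it induces a map
$$
\Theta\colon H^k(Q;\Ind_\Lambda^QY)\longrightarrow H^k(\Lambda;Y).
$$
Let $c\colon\Lambda^{k+1}\to Y$ be a homogeneous cocycle, and let $p\colon Q\to\Lambda$ be a $\Lambda$-equivariant Borel map. The class of $c$ lies in the image of $\Theta$ whenever
\begin{equation}\label{eq:int}
\int_{\Lambda\backslash Q}\big\|c\big(p(yg_0),\ldots,p(yg_k)\big)\big\|\,dy<\infty\qquad\text{for all }g_0,\ldots,g_k\in Q.
\end{equation}
Indeed, in that case $f=c\circ(p,\ldots,p)$ defines a cocycle $\Phi$ as above.

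If $\Lambda$ is cocompact, choose $p$ so that $p^{-1}(1)$ is relatively compact. Then the integrand in \eqref{eq:int} takes finitely many values. Hence \textit{$\Theta$ is surjective for cocompact lattices}.

\begin{thm}\label{thm:adm}
If $M$ is a semisimple group of rank $m$ and $X$ is an admissible $M$-module, then $H^k(M;X)=0$ for $k<m$.
\end{thm}

\begin{proof}
We use induction on $m$. There is nothing to prove for $m=0$.

Let $m\geq1$ and $I\neq\Delta$, and take $\Lambda_I\times\Z^d$ as in Lemma~\ref{lem:Levi}. We check the hypotheses of Theorem~\ref{thm:comm}. Condition (1) follows from (a) and Lemma~\ref{lem:pair}(i). Condition (2) follows from Lemma~\ref{lem:Levi} and (b), with $\Omega$ a point.

By Lemma~\ref{lem:indadm}, the $M_I$-module $\Ind_{\Lambda_I}^{M_I}(X^\omega)$ is admissible. By induction, its cohomology vanishes below degree $|I|$. Since $\Theta$ is surjective, $H^k(\Lambda_I;X^\omega)=0$ for $k<|I|$. This is condition (3).

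Theorem~\ref{thm:comm} now gives $H^k(\Lambda_I\times\Z^d;X)=0$ for $k\leq|I|$. Restriction to a cocompact lattice is injective, so $H^k(L_I;X)=0$ for $k\leq|I|$. Theorem~\ref{thm:Levi} completes the induction.
\end{proof}

\begin{proof}(\textit{Theorem \ref{thm:main} for $\Gamma=G$})
By Proposition~\ref{prop:base} and Theorem~\ref{thm:adm}, $H^k(G;B/B^G)=0$ for $k<r$. The map $B\to B/B^G$ has a continuous section by the Bartle--Graves theorem. The resulting long exact sequence gives the assertion.
\end{proof}

\section{\textbf{Lattices and polynomial cocycles}}\label{sec:lat}

For non-cocompact lattices we use polynomial cocycles, as in \cite{BS1}.

\begin{lem}\label{lem:poly}
Let $\Gamma$ be a lattice in $G$ and $Y$ a $\Gamma$-module. Then $\Theta\colon H^k(G;\Ind_\Gamma^GY)\to H^k(\Gamma;Y)$ is surjective for $k<r$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is not cocompact. Then $F$ is Archimedean, and $G$ is a connected simple Lie group with finite center. Let $d_\Gamma$ be a word metric on $\Gamma$, and let $d_G$ be a left invariant Riemannian metric on $G$. We use three known results.
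\begin{itemize}
\item The group $\Gamma$ acts properly and cocompactly on a contractible simplicial complex $\mathcal E$. For $2\leq j<r$, every integral $(j-1)$-cycle of mass $v$ in $\mathcal E$ bounds a $j$-chain of mass at most $Cv^2$ (Leuzinger--Young \cite{LY}).
\item On $\Gamma$ we have $d_\Gamma\leq C(1+d_G)$ (Lubotzky--Mozes--Raghunathan \cite{LMR}).
\item The function $y\mapsto d_G(y,\Gamma)$ on $\Gamma\backslash G$ has an exponentially decaying tail \cite{KM}.
\end{itemize}

We construct an equivariant chain map $\theta_j\colon\Z[\Gamma^{j+1}]\to C_j(\mathcal E)$ inductively on orbit representatives. In degree $0$ we use an orbit map, in degree $1$ shortest paths, and in higher degrees fillings of least mass. By the first result, for $j<r$ the mass of $\theta_j(\gamma_0,\ldots,\gamma_j)$ is bounded by a polynomial in $\max_{i,l}d_\Gamma(\gamma_i,\gamma_l)$.

Stabilizers in $\mathcal E$ are finite, so both complexes become projective resolutions over $\C\Gamma$. Thus every class in $H^k(\Gamma;Y)$ is the pull-back by $\theta_k$ of an equivariant cocycle on $\mathcal E$. Such a cocycle is bounded on simplices, because the action on $\mathcal E$ is cocompact and the action on $Y$ is isometric. So every class of degree $k<r$ has a representative $c$ of polynomial growth.

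Let $p(y)$ be a point of $\Gamma$ nearest to $y$, chosen in a Borel and equivariant way. Then $d_G(p(yg),y)\leq d_G(y,\Gamma)+2d_G(1,g)$. By the second result, for fixed $g_0,\ldots,g_k$ the integrand in \eqref{eq:int} is bounded by a polynomial in $d_G(y,\Gamma)$. By the third result, it is integrable.
\end{proof}

\begin{proof}(\textit{Theorem \ref{thm:main} for lattices})
Put $W=\Ind_\Gamma^GB$. This is a noncommutative $L^1$ space, and $W^G$ consists of the constant functions with values in $B^\Gamma$. Let $k<r$. By the theorem for $G$ and Lemma~\ref{lem:poly}, the composition
$$
H^k(G;B^\Gamma)=H^k(G;W^G)\longrightarrow H^k(G;W)\xrightarrow{\ \Theta\ }H^k(\Gamma;B)
$$
is surjective. On cochains it is the inclusion
$$
L^0(G^{k+1};B^\Gamma)^G\subset L^0(G^{k+1};B^\Gamma)^\Gamma\subset L^0(G^{k+1};B)^\Gamma .
$$
This proves the last assertion of the theorem, and also the surjectivity of $H^k(\Gamma;B^\Gamma)\to H^k(\Gamma;B)$.

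Since $\Gamma$ is of type $FP_\infty$, we have $H^k(\Gamma;B^\Gamma)=H^k(\Gamma;\C)\otimes B^\Gamma$. Suppose that $\sum_i\beta_i\otimes\xi_i$ maps to zero in $H^k(\Gamma;B)$, where the $\beta_i$ are linearly independent. Applying any invariant functional $\phi$ on $B$, we get $\phi(\xi_i)=0$ for all $i$. By Lemma~\ref{lem:Mazur} we may take $\phi=\phi_{\xi_i}$. Hence $\xi_i=0$, and the map is injective.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $F$ be non-Archimedean and $\Gamma$ torsion-free. The Bruhat--Tits building has dimension $r$ and carries a non-zero square summable $r$-cycle, coming from the Steinberg representation \cite{BW}. This cycle annihilates the coboundary of every summable cochain, but it does not annihilate every finitely supported $r$-cochain. Hence $H^r(\Gamma;\ell^1(\Gamma))\neq0$, although $\ell^1(\Gamma)^\Gamma=0$.
\end{rem}

\section{\textbf{Applications}}\label{sec:appli}

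\subsection{\textbf{Stability in the trace norm}}

The passage from cohomology to stability is the defect diminishing argument of \cite{DGLT}.

\begin{proof}(\textit{Corollary \ref{cor:stab}})
Theorem~\ref{thm:main} with $B=\C$ gives $H^2(\Gamma;\C)=0$. By the same theorem, $H^2(\Gamma;B)=0$ for every isometric representation on a noncommutative $L^1$ space $B$.

We claim that there are $\varepsilon,C'>0$ with the following property. If $0<\df_1(\varphi)\leq\varepsilon$, then some $\psi\colon S\to U(\cH)$ satisfies
$$
\max_{s\in S}\|\psi(s)-\varphi(s)\|_1\leq C'\df_1(\varphi),\qquad\df_1(\psi)\leq\tfrac12\df_1(\varphi).
$$
Suppose not. For each $n$, choose a counterexample $\varphi_n\colon S\to U(\cH_n)$ for $\varepsilon=1/n$ and $C'=n$, and put $\varepsilon_n=\df_1(\varphi_n)$. In $\mathcal U=\prod_nU(\cH_n)$, consider the normal subgroups
\begin{align*}
\mathcal A_1&=\{(u_n):\textstyle\lim_\omega\varepsilon_n^{-1}\|u_n-1\|_1<\infty\},\\
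\mathcal A_0&=\{(u_n):\textstyle\lim_\omega\varepsilon_n^{-1}\|u_n-1\|_1=0\}.
\end{align*}
The maps $\varphi_n$ define a homomorphism $\Gamma\to\mathcal U/\mathcal A_1$.

Let $B$ be the ultraproduct of the trace classes of the $\cH_n$. The group $\mathcal U$ acts on $B$ by conjugation, and $\mathcal A_1$ acts trivially because $\varepsilon_n\to0$. So $B$ is a $\Gamma$-module. Let $B_{\rm sk}$ be its skew-adjoint part. Since $B=B_{\rm sk}\oplus iB_{\rm sk}$ equivariantly, we have $H^2(\Gamma;B_{\rm sk})=0$.

The trace norm is submultiplicative. Hence $(u_n)\mapsto(\varepsilon_n^{-1}(u_n-1))$ is an equivariant homomorphism $\mathcal A_1\to B_{\rm sk}$ with kernel $\mathcal A_0$. It is surjective, as one sees by taking $u_n=\exp(\varepsilon_nx_n)$. So we have an extension
$$
0\longrightarrow B_{\rm sk}\longrightarrow\mathcal U/\mathcal A_0\longrightarrow\mathcal U/\mathcal A_1\longrightarrow1 .
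$$
Its pull-back to $\Gamma$ splits, so our homomorphism lifts to $\mathcal U/\mathcal A_0$. Represent the lifts of the generators by maps $\psi_n\colon S\to U(\cH_n)$. Along $\omega$, we have $\|\psi_n(s)-\varphi_n(s)\|_1=O(\varepsilon_n)$ and $\df_1(\psi_n)=o(\varepsilon_n)$. This contradicts the choice of the $\varphi_n$, and the claim is proved.

Iterating the claim gives a sequence of maps whose successive distances in the trace norm sum to at most $2C'\df_1(\varphi)$. Its limit is unitary and has defect zero.
\end{proof}

\subsection{\textbf{Fixed points, linear inequalities and $C^*$-algebras}}

\begin{proof}(\textit{Corollary \ref{cor:other}})
(i) The lattice $\Gamma$ has property (T), so its abelianization is finite. By Theorem~\ref{thm:main}, $H^1(\Gamma;B)\cong\mathrm{Hom}(\Gamma,B^\Gamma)=0$.

(ii) Suppose that no such constant exists in some degree $k<r$. Then there are modules $B_n$ and cochains $c_n\in C^k(B_n)$ with $\|c_n\|\leq2$, $\dist(c_n,Z^k(B_n))=1$ and $dc_n\to0$. Let $B$ be the ultraproduct of the $B_n$. Property (T), Lemma~\ref{lem:Mazur} and \eqref{eq:Mazur} show that $B^\Gamma$ is the ultraproduct of the $B_n^\Gamma$.

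By Theorem~\ref{thm:main}, the cocycle $(c_n)$ equals $db+z$, where $b\in C^{k-1}(B)$ and $z\in Z^k(B^\Gamma)=Z^k(\C)\otimes B^\Gamma$. Both terms are represented by sequences of cocycles. This contradicts $\dist(c_n,Z^k(B_n))=1$.

(iii) The dual $A^*$ is the predual of the von Neumann algebra $A^{**}$. The absolute value of an invariant functional is invariant, so $(A^*)^\Gamma=0$. Hence $H^k(\Gamma;A^*)=0$ for $k<r$.

The complex $C^\bullet(A^*)$ is dual to the chain complex which computes $H_\bullet(\Gamma;A)$. By (ii), its differentials have closed range in degrees $k<r$. By the closed range theorem, $H_k(\Gamma;A)$ is then a Banach space with dual $H^k(\Gamma;A^*)$. Therefore $H_k(\Gamma;A)=0$.
\end{proof}

\end{document}
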